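\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Sharp error bounds for thresholding through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the Merriman--Bence--Osher thresholding scheme converges to mean curvature flow past singularities. For arbitrary bounded Lipschitz level set data we compute the worst error exactly: after $k$ steps of size $h$ it is the Lipschitz constant times $a_k\sqrt h$, where $a_k\sim\sqrt{\log k}$ does not depend on the dimension. For flows whose singularities are of mean convex type we prove that the scheme is first order accurate up to a logarithm, with error $O(h\log(1/h))$ in space-time. This covers mean convex hypersurfaces in every dimension, all embedded spheres in $\R^3$, and generic closed surfaces in $\R^3$. The proof treats the truncation error as a running cost and bounds it by a restraint function. The example of a shrinking ball shows that the logarithm cannot be removed.
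\end{abstract}
\maketitle

\section{Introduction}
In this paper we estimate the error of the thresholding scheme
\begin{equation}\label{scheme}
E^h_{k+1}=T_hE^h_k,\qquad T_hE:=\{x\in\R^n:\ e^{h\Delta}1_E(x)\ge 1/2\},\qquad E^h_0=E_0,
\end{equation}
where $n\ge2$. It was proposed by Merriman, Bence and Osher \cite{MBO} to compute motion by mean curvature. The exact motion is given, for all times, by the level sets of the viscosity solution \cite{ES,CGG} of
\begin{equation}\label{lse}
g_t=F[g]:=\Delta g-\frac{D^2g\,Dg\cdot Dg}{|Dg|^2},\qquad g(\cdot,0)=g_0.
\end{equation}
Our standing assumption is:
\smallskip

\noindent{\bf (H0)} the function $g_0:\R^n\to\R$ is bounded and Lipschitz continuous.
\smallskip

A main attraction of \eqref{scheme} is that it passes through changes of topology without any intervention. Its convergence past singularities was proved by Evans \cite{Ev} and by Barles and Georgelin \cite{BG}. A variational theory was developed in \cite{EO,LO} and, for mean convex sets, in \cite{FL}. These results give no rate. The error is known to be $O(h)$ as long as the flow is smooth, by a theorem of K.~Ishii \cite{Is} (see also \cite{Ru,SY}), but the constant depends on curvature bounds. Error bounds which survive singularities exist for other approximations: a double obstacle phase field method \cite{NV}, the Crandall--Lions difference scheme \cite{De}, and the Kohn--Serfaty game in convex plane domains \cite{KS}. For thresholding, to our knowledge, no rate was known from the first singular time on. In particular, it was open whether first order accuracy persists.

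We answer both questions. Theorem \ref{TA} gives the exact worst error under (H0) alone, so that fattening is allowed. At a fixed positive time this error has order $\sqrt{h\log(1/h)}$. Theorem \ref{TB} gives the sharp order $h\log(1/h)$ for the following class of flows.

Let $E_0$ be the closure of a smooth bounded open set, and let $g_0$ be the truncated signed distance from $\partial E_0$, positive inside. Put $E_t:=\{g(\cdot,t)\ge0\}$ and $\M:=\{g=0\}$. The set $\M$ is compact in space-time. A point of $\M$ is \emph{regular} if, near it, $\M$ is the track of a smooth embedded mean curvature flow across which $g$ changes sign. The remaining points form the compact \emph{singular set} $\cS\subset\{t>0\}$. We write $H$ for the mean curvature and consider the hypothesis:
\smallskip

\noindent{\bf (H1)} (a) Each singular point has an open neighborhood $B\times I$ in which $g$ has the sign of $\varsigma\,(U(x)-t)$, for some $\varsigma\in\{1,-1\}$ and some $C^1$ function $U:B\to I$. Moreover, $DU(x)=0$ if and only if $(x,U(x))\in\cS$.

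(b) Let regular points $X_j$ tend to a singular point. Then a subsequence of the flows centered at $X_j$ and parabolically rescaled by $|H(X_j)|$ converges smoothly, in a backward neighborhood of the origin, to a smooth, convex, noncollapsed ancient flow.
\smallskip

\noindent By known structure theorems, (H1) holds for all mean convex initial data and for generic surfaces in $\R^3$. The singularities may be degenerate and need not be isolated.

Our method has an analogue in feedback stabilization, whose terminology we borrow. Lai and Motta \cite{LM} show that the cost accumulated by a sample-and-hold trajectory is at most $W/p_0$ when $W$ is a \emph{Minimum Restraint Function}, that is, a Lyapunov function whose decrease exceeds $p_0$ times the running cost. The small neighborhood of the target in which the sampling is too coarse is handled by a separate argument. Following \cite{CLSS,Ri}, they regularize nonsmooth functions by inf-convolution and glue the pieces along layers.

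In our problem the sampling time is $h$, the target is $\cS$, and the running cost is the relative truncation error, of size $hH^2$. We construct a restraint function $W=\log|H|+O(1)$ for the cost $H^2$. It bounds the accumulated error by $Ch\log(1/h)$ wherever the curvature is resolved by the heat kernel. In the remaining region we use the distance from the evolving set, which is the inf-convolution of its indicator, and the two barriers are glued along a layer. Two further ingredients have earlier sources. The fact that this distance is a supersolution of the heat equation is due to Soner \cite{So} and to Evans, Soner and Souganidis \cite{ESS}, and distance functions were applied to \eqref{scheme} in \cite{GIO}. The correction term in $W$, and the use of the Codazzi equations to exploit it, go back to Huisken \cite{Hu84,Hu90}.

After the preliminaries below, Section \ref{Sbar} introduces barriers and two estimates for a single step. The main theorems are stated and proved in Section \ref{Smain}, and Section \ref{SH1} lists flows which satisfy (H1). Section \ref{Sex} treats the shrinking ball. A Taylor expansion is deferred to the Appendix.

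\subsection{Notation and preliminaries}
We write $B(x,r)$ for the closed ball and $D$ for derivatives in space. The letter $Z=(Z_1,\dots,Z_n)$ denotes a standard Gaussian vector. Given $x$, we set
$$X:=x+\sqrt{2h}\,Z,\qquad\text{so that}\qquad e^{h\Delta}1_E(x)=\PP(X\in E).$$
For continuous $\varphi$, let $S_h\varphi(x)$ be the median of $\varphi(X)$, which is unique. Then $\{S_h\varphi\ge c\}=T_h\{\varphi\ge c\}$, so $S_h$ applies \eqref{scheme} to all level sets at once. The operator $S_h$ is monotone and odd, preserves Lipschitz constants, and commutes with continuous nondecreasing functions.

Let $\cE$ be one of the space-time sets $\{g\ge c\}$, $\{g\le c\}$. Its indicator is a viscosity subsolution of \eqref{lse} (see \cite{ES,CGG,BSS}). Explicitly:
\smallskip

\noindent{\bf (P)} if $\varphi$ is smooth and $\varphi|_{\cE}$ has a local minimum at a point with $t>0$, then $\varphi_t\le\Delta\varphi-D^2\varphi\,e\cdot e$ there, for some $|e|\le1$. If $D\varphi\ne0$, then $e=D\varphi/|D\varphi|$.
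\smallskip

On a smooth flow, $A$ is the second fundamental form, $\nabla$ and $\Delta_\Gamma$ are the intrinsic derivative and Laplacian, and $d/dt$ is the normal time derivative. Where $H>0$, put $\mathcal P:=d/dt-\Delta_\Gamma-2\nabla\log H\cdot\nabla$. The evolution equations of \cite{Hu84,Hu90} give
\begin{equation}\label{huisken}
\mathcal P\log H=|A|^2-|\nabla\log H|^2,\qquad
\mathcal P\,\frac{|A|^2}{H^2}=-2\Big|\nabla\frac AH\Big|^2 .
\end{equation}
Such a flow is \emph{noncollapsed} if, for some $\alpha>0$, it has interior and exterior tangent balls of radius $\alpha/H$ at every point.

\begin{Lemma}\label{Lsplit}
If $A$ has rank one at some point of a smooth, convex, noncollapsed ancient flow, then $\nabla H=0$ at that point.
\end{Lemma}
Indeed, by Hamilton's strong maximum principle \cite{Ha}, the flow up to that time is the product of $\R^{n-2}$ and a convex ancient curve shortening flow. By \cite{BLT} the latter is a shrinking circle, an Angenent oval or a grim reaper, and the last two are collapsed.

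\section{Barriers and one-step estimates}\label{Sbar}
\begin{Definition}[Barrier]
A finite or infinite sequence of Borel sets $K_0,K_1,\dots$ is a \emph{barrier} if $\PP(X\in K_k)>1/2$ for every $x\in K_{k+1}$.
\end{Definition}
By induction, a barrier with $K_0\subset E_0$ satisfies $K_k\subset E^h_k$ for all $k$. Likewise, a barrier with $K_0\cap E_0=\emptyset$ satisfies $K_k\cap E^h_k=\emptyset$.

The first estimate needs no regularity. It says that a stationary hyperplane is the worst case for one step of diffusion.

\begin{Lemma}\label{Ldist}
Assume {\rm(H0)}, let $\cE$ be as in {\rm(P)}, and let $d(x,t)\in[0,+\infty]$ be the distance from $x$ to the slice of $\cE$ at time $t$. Then, for all $x\in\R^n$, $t\ge0$ and $h,\delta>0$,
$$\PP\big(d(X,t)\le\delta\big)\ \ge\ \PP\big(|d(x,t+h)+\sqrt{2h}\,Z_1|\le\delta\big).$$
The right-hand side is a nonincreasing function of $d(x,t+h)$.
\end{Lemma}
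\begin{proof}
We may take $t=0$. Let $q_0:\R\to[0,1]$ be smooth, even, nonincreasing on $[0,\infty)$, supported in $[-\delta,\delta]$ and not identically zero. Let $q(s,\tau)$ be the bounded solution of $q_\tau=q_{ss}$ with datum $q_0$. It is even in $s$, with $q_s<0$ for $s,\tau>0$ and $q_{ss}(0,\tau)\le0$. For $\eps>0$ set
$$V(x,\tau):=e^{\tau\Delta}\big[q_0(d(\cdot,0))\big](x)+\eps\big(|x|^2+(2n+1)\tau\big),$$
so that $V_\tau-\Delta V=\eps$. We claim that
$$\Psi(x,y,\tau):=q(|x-y|,\tau)-V(x,\tau)\le0\qquad\forall x\in\R^n,\ (y,\tau)\in\cE.$$

Suppose not. The set $\cE$ is closed and the positive superlevel sets of $\Psi$ are bounded, so $\Psi$ has a positive maximum at some $(x,y,\tau)$. Here $\tau>0$, since $\Psi\le0$ for $\tau=0$. Let $s:=|x-y|$. Translating $x$ and $y$ together, we see that
$$(y',\tau')\mapsto V(y'+x-y,\tau')-q(s,\tau')$$
is minimal on $\cE$ at $(y,\tau)$. Property (P) then gives
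\begin{equation}\label{contr}
\eps+D^2V(x,\tau)\,e\cdot e\le q_{ss}(s,\tau).
\end{equation}
On the other hand, $x$ maximizes $\Psi(\cdot,y,\tau)$. If $s>0$, then $DV=q_s\,(x-y)/s\ne0$. Thus $e$ is a unit vector parallel to $x-y$, and $D^2V e\cdot e\ge q_{ss}$. If $s=0$, then $D^2Ve\cdot e\ge q_{ss}|e|^2\ge q_{ss}$. Both cases contradict \eqref{contr}.

Letting $\eps\to0$ in the claim, we get $\EE\,q_0(d(X,0))\ge q(d(x,h),h)$. Now let $q_0$ increase to $1_{(-\delta,\delta)}$. The last assertion follows from $q_s\le0$.
\end{proof}

The second estimate is a scale invariant form of the usual consistency of the scheme (compare \cite{Ru}). It is proved in the Appendix.

\begin{Lemma}\label{Lcons}
Let $0<h\le\lambda^2$, and let $\varphi$ be smooth on $B(x,\lambda)\times[t-h,t]$. Assume that $p:=|D\varphi(x,t)|>0$ and that, on this cylinder,
$$|\partial_t^jD^m\varphi|\le\Lambda\,p\,\lambda^{1-m-2j}\qquad\text{for }2\le m+2j\le4.$$
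Then the event $\{|X-x|\le\lambda,\ \varphi(X,t-h)>\varphi(x,t)\}$ has probability
$$\frac12+\frac{\sqrt h}{2\sqrt\pi\,p}\,\big(F[\varphi]-\varphi_t\big)(x,t)+O\big(h^{3/2}\lambda^{-3}\big),$$
where the implied constant depends only on $n$ and $\Lambda$.
\end{Lemma}

\section{Main results}\label{Smain}
Set $a_0:=0$, and let $a_{k+1}$ be the median of $|a_k+\sqrt2\,Z_1|$.

\begin{Theorem}\label{TA}
Assume {\rm(H0)}. Then, for all $h>0$ and $k\ge0$,
\begin{equation}\label{estA}
\sup_{x\in\R^n}|S_h^kg_0(x)-g(x,kh)|\le\Lip(g_0)\,a_k\sqrt h .
\end{equation}
For all $n$, $h$ and $k$, equality holds for some nonconstant $g_0$. Moreover, $a_k/\sqrt{\log k}\to1$ as $k\to\infty$.
\end{Theorem}

\begin{Theorem}\label{TB}
Assume {\rm(H1)}. There exist $C,h_0>0$, depending only on $E_0$, such that for all $h\le h_0$ and $k\ge0$,
\begin{equation}\label{estB}
\dist\big((x,kh),\M\big)\le C\,h\log(1/h)\qquad\forall x\in E^h_k\,\triangle\,E_{kh}.
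\end{equation}
Here $\triangle$ is the symmetric difference and $\dist$ is the Euclidean distance in $\R^{n+1}$.
\end{Theorem}

The two proofs occupy the next two subsections.

\subsection{Proof of the estimate for Lipschitz data}
For $s\ge0$, let $m(s)$ be the median of $|s+\sqrt{2h}\,Z_1|$. The function $m$ is continuous and nondecreasing, and its iterates satisfy $m^k(0)=a_k\sqrt h$.

Fix $x$ and $k$. Put $c:=g(x,kh)$, $\cE:=\{g\ge c\}$ and $d_j:=d(\cdot,jh)$. Since $d_k(x)=0$, Lemma \ref{Ldist} shows that $d_0,\dots,d_k$ are finite and that $S_hd_j\le m\circ d_{j+1}$. As $S_h$ is monotone and commutes with $m$, we obtain
$$S^k_hd_0(x)\le m^k(d_k(x))=a_k\sqrt h.$$
Now $g_0\ge c-\Lip(g_0)\,d_0$, and therefore $S_h^kg_0(x)\ge c-\Lip(g_0)\,a_k\sqrt h$. The same argument for $-g$ completes the proof of \eqref{estA}.

For equality, take $g_0(x)=\min\{|x_1|,M\}$ with $M>a_k\sqrt h$. This is a stationary solution of \eqref{lse}, while $S_h^kg_0(x)=\min\{m^k(|x_1|),M\}$. Hence the error at the origin is exactly $a_k\sqrt h$.

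Finally, the definition of $a_{k+1}$ means that $a_{k+1}>a_k$ and
$$\PP\big(0<\sqrt2\,Z_1\le a_{k+1}-a_k\big)=\PP\big(\sqrt2\,Z_1>a_{k+1}+a_k\big).$$
It follows that $a_k\to\infty$, that $a_{k+1}-a_k\to0$, and then that $a_{k+1}-a_k=\exp(-(1+o(1))a_k^2)$. Counting the steps needed to reach $a_k$ gives $k=\exp((1+o(1))a_k^2)$. \qed

\subsection{Proof of the first order estimate}
We begin by choosing a good defining function for $\M$.

\begin{Lemma}\label{Lu}
Assume {\rm(H1)}. There are constants $\eta,\rho_0\in(0,1)$ and $\gamma,C_0,C>0$, and a continuous function $u$ on $\R^n\times[0,\infty)$, with the sign of $g$ and equal to $-1$ outside a compact set, for which the following holds on $\N:=\{|u|\le\eta\}$.
\begin{itemize}
\item[(i)] The function $u$ is $C^1$ and $\dist(\cdot,\M)\le C|u|$. Where $\rho:=|Du|$ is positive, $u$ is smooth and $|u_t-F[u]|\le\gamma|u|$.
\item[(ii)] The compact set $\N\cap\{\rho\le\rho_0\}$ is covered by open sets on which $u=\varsigma\,(U(x)-t)$, with $U$ and $\varsigma$ as in {\rm(H1)}.
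\item[(iii)] Where $0<\rho\le\rho_0$, one has $u_t=F[u]$, $|D^mu|\le C\rho^{2-m}$ for $2\le m\le6$, and
\begin{equation}\label{pinch}
|\nabla\log H|^2\le\frac12|A|^2+2C_0\Big|\nabla\frac AH\Big|^2 .
\end{equation}
Here $A$ and $H=1/\rho$ refer to the flow at the point $(x,U(x))$.
\end{itemize}
\end{Lemma}
\begin{proof}
We glue three kinds of functions by a finite partition of unity. Near singular points we use $\varsigma(U-t)$. On neighborhoods of regular points, chosen disjoint from $\cS$, we use the signed distance from the front. Off $\M$ we use the sign of $g$.

Two functions of the first kind coincide near any point of $\M$ at which both are defined. Hence $u$ has the form $\varsigma(U-t)$ near each singular point. There the level sets of $U$ are time slices of the flow, so $u_t=F[u]$ where $\rho>0$. Near a regular point, $u$ is smooth with $Du\ne0$, and the smooth function $u_t-F[u]$ vanishes on $\{u=0\}$.

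For small $\eta$ and $\rho_0$, the set $\N$ lies in any given neighborhood of $\M$, and $\N\cap\{\rho\le\rho_0\}$ lies in any given neighborhood of $\cS$. This proves (i) and (ii), and it suffices to prove the inequalities in (iii) near $\cS$.

The quantities $\rho^{m-2}|D^mU|$ are invariant under parabolic rescaling. By (H1)(b), they are bounded along a subsequence of any sequence of regular points approaching $\cS$. So they are bounded near $\cS$.

Suppose that \eqref{pinch} fails for every $C_0$ and every neighborhood of $\cS$. Then there are regular points $X_j$, tending to a singular point, at which it fails with $C_0=j$. The inequality is scale invariant. Thus the limit flow in (H1)(b) has $H=1$, $\nabla H\ne0$ and $\nabla(A/H)=0$ at the origin. The last equation reads $\nabla_kA_{ij}=A_{ij}\nabla_kH$, and the Codazzi equations give $A_{ij}\nabla_kH=A_{kj}\nabla_iH$. Since $\nabla H\neq0$, the matrix $A$ has rank one. This contradicts Lemma \ref{Lsplit}.
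\end{proof}

With $\nu:=Du/\rho$ and $\Pi:=I-\nu\otimes\nu$, the linearization of $F$ at $u$ is
$$\cL w:=\operatorname{tr}(\Pi D^2w)-\frac2\rho\,\Pi D\rho\cdot Dw .$$

\begin{Proposition}[Restraint function]\label{PW}
After decreasing $\rho_0$, there is a smooth function $W\ge0$ on $\N\cap\{\rho>0\}$ such that
\begin{equation}\label{Wb}
|W+\log\rho|\le C,\qquad|\partial_t^jD^mW|\le C\rho^{-m-2j}\quad\text{for }1\le m+2j\le4 .
\end{equation}
Where $\rho<\rho_0/2$, it satisfies $W_t=0$ and the decrease condition
\begin{equation}\label{decr}
\cL W+p_0\,\rho^{-2}\le0,\qquad p_0:=\frac1{2n}.
\end{equation}
\end{Proposition}
\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\rho_0/2]$ and to $0$ on $[\rho_0,\infty)$. Define
$$W:=\chi(\rho)\Big(\log H-C_0\frac{|A|^2}{H^2}\Big).$$
Since $H=1/\rho$ and $|A|/H=|\Pi D^2u\,\Pi|$, Lemma \ref{Lu} gives \eqref{Wb}, and also $W\ge0$ if $\rho_0$ is small.

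Where $\rho<\rho_0/2$, the function $W$ locally depends only on $x$. The restriction of such a function to a mean curvature flow satisfies $(d/dt-\Delta_\Gamma)W=-\operatorname{tr}(\Pi D^2W)$. Moreover, $\Pi D\rho/\rho=-\nabla\log H$. Hence $\cL W=-\mathcal PW$. By \eqref{huisken} and \eqref{pinch},
$$\mathcal PW=|A|^2-|\nabla\log H|^2+2C_0\Big|\nabla\frac AH\Big|^2\ge\frac{|A|^2}2\ge\frac{H^2}{2n}.\qedhere$$
\end{proof}

Put $r:=e^{-W}$, extended by $0$ where $\rho=0$. Then $r\le1$ and $C^{-1}\rho\le r\le C\rho$. The function $r$ is continuous and has bounded first derivatives where it is positive. So it is Lipschitz continuous along segments contained in $\N$.

We can now prove Theorem \ref{TB}. Fix $T$ such that $u=-1$ for $t\ge T-1$, and consider the times $t_k:=kh\le T$. We choose in turn a small $\theta\in(0,1)$, a large $a$ and a large $R$, and then take $h$ small. Constants denoted by $c$ and $C$ are positive and independent of $a$, $R$ and $h$. Set
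$$\ell:=5\sqrt{h\log(1/h)},\qquad \delta_k:=2\ell-kh^2,\qquad b(t):=\ell^2e^{(\gamma+1)t}.$$
For small $h$ we have $\PP(|X-x|>\ell)\le h^4$ and $\ell\le\delta_k\le2\ell$. Define the decreasing function
$$\Theta(s):=ah\log\frac1s+R^{3/2}\ell^2\Big(\frac{R\ell}{s}\Big)^\theta,\qquad0<s\le1.$$

\smallskip
{\sc Step 1} (the resolved region). On $\N\cap\{r\ge R\ell\}$, put
$$\omega:=\Theta(r),\qquad\psi:=u-b(t)-\omega .$$
We claim that
\begin{equation}\label{gain}
F[\psi]-\psi_t+\gamma\psi\ge c\,ah\,\rho^{-2}\qquad\text{wherever }\psi\ge0 .
\end{equation}
As a function of $W$, $\omega$ is $ahW$ plus a positive multiple of $e^{\theta W}$. Denote its $W$-derivatives by primes. Those of order at least two lie between $0$ and $\theta\omega'$. Set $\sigma:=\omega'/r^2$. As soon as $ah\le\ell^2$, we have, using \eqref{Wb},
\begin{equation}\label{sig}
\frac{ah}{r^2}\le\sigma\le\frac2{\sqrt R},\qquad
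|\partial_t^jD^m\omega|\le C\sigma\rho^{2-m-2j}\quad\text{for }1\le m+2j\le4 .
\end{equation}
In particular, $\rho/2\le|D\psi|\le2\rho$ for large $R$.

Suppose first that $\rho<\rho_0/2$. The operator $F$ is linear in the Hessian and homogeneous of degree zero in the gradient, and $|D^2u|\le C$. So \eqref{sig} gives $F[\psi]\ge F[u]-\cL\omega-C\sigma^2$. By \eqref{Wb} and \eqref{decr},
$$-\cL\omega=-\omega'\cL W-\omega''|\Pi DW|^2\ge(p_0-C\theta)\,\omega'\rho^{-2}.$$
We fix $\theta$ with $C\theta\le p_0/2$. Since $u_t=F[u]$, $\omega_t=0$ and $b$ is increasing, we get $F[\psi]-\psi_t\ge c\sigma-C\sigma^2$. For large $R$, this and \eqref{sig} imply \eqref{gain}.

Suppose next that $\rho\ge\rho_0/2$. Here $\omega$ and its derivatives are $O(h+\ell^{2+\theta})=o(\ell^2)$ as $h\to0$, for fixed $a$ and $R$. If $\psi\ge0$, then $|u|=\psi+b+\omega$, and Lemma \ref{Lu}(i) gives
$$F[\psi]-\psi_t+\gamma\psi\ge(\gamma+1)b-\gamma b-o(\ell^2)\ge\ell^2/2 .$$
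As $\ell^2/h\to\infty$, we obtain \eqref{gain} again.

\smallskip
{\sc Step 2} (gluing). We work in $\N':=\{|u|\le\eta/2\}$, at time $t_k$. Where $r\le4R\ell$, define
$$\xi_k(x):=\max_{B(x,\delta_k)}u(\cdot,t_k)-b(t_k)-\Theta(2R\ell).$$
On this ball $\rho\le CR\ell$, so the maximum exceeds $u(x,t_k)$ by at most $CR\ell^2$.

Since $\Theta$ is decreasing, $\xi_k\ge\psi$ where $R\ell\le r\le2R\ell$. Where $3R\ell\le r\le4R\ell$, we have instead, for large $R$,
$$\psi-\xi_k\ge\Theta(2R\ell)-\Theta(3R\ell)-CR\ell^2\ge\big((2^{-\theta}-3^{-\theta})R^{3/2}-CR\big)\ell^2\ge0 .$$
Therefore the function
$$\phi_k:=\begin{cases}\xi_k&\text{if } r\le2R\ell,\\ \max\{\xi_k,\psi(\cdot,t_k)\}&\text{if }2R\ell<r<3R\ell,\\ \psi(\cdot,t_k)&\text{if } r\ge3R\ell\end{cases}$$
satisfies
\begin{equation}\label{overlap}
\phi_k\ge\xi_k\ \text{ where }r\le4R\ell,\qquad\phi_k\ge\psi(\cdot,t_k)\ \text{ where }r\ge R\ell .
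\end{equation}
Moreover, $0<u-\phi_k\le C_*\ell^2$, with $C_*$ depending on $a$ and $R$ but not on $h$. Let
$$K_k:=\{x:\ u(x,t_k)>\eta/2\}\cup\{x:\ (x,t_k)\in\N',\ \phi_k(x)\ge0\}.$$
Then
\begin{equation}\label{sandwich}
\{u(\cdot,t_k)\ge C_*\ell^2\}\subset K_k\subset\{u(\cdot,t_k)>0\}.
\end{equation}

\smallskip
{\sc Step 3} (the sets $K_k$ form a barrier). Let $x\in K_{k+1}$. If $u(x,t_{k+1})\ge\eta/4$, then $B(x,\ell)\subset K_k$ by \eqref{sandwich} and the uniform continuity of $u$, so $\PP(X\in K_k)\ge1-h^4$.

Otherwise, a neighborhood of $(x,t_{k+1})$ of fixed size lies in $\N'$, and one of the following two cases occurs.

\smallskip
{\sc Case 1:} $r\ge2R\ell$ and $\psi\ge0$ at $(x,t_{k+1})$. Let $\lambda:=\kappa\,\rho(x,t_{k+1})$, where $\kappa>0$ is a small constant independent of $a$, $R$ and $h$. For large $R$ we have $\lambda\ge\ell\ge\sqrt h$. On $B(x,\lambda)\times[t_k,t_{k+1}]$, the function $r$ stays within a factor $2$ of $r(x,t_{k+1})$. In particular, $r\ge R\ell$ there.

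We apply Lemma \ref{Lcons} to $\varphi:=e^{-\gamma(t-t_{k+1})}\psi$. By Lemma \ref{Lu} and \eqref{sig}, its hypotheses hold with $\Lambda$ independent of $a$, $R$ and $h$. On the event described in that lemma we have $\psi(X,t_k)>0$, and hence $X\in K_k$ by \eqref{overlap}. Thus \eqref{gain} yields
$$\PP(X\in K_k)\ge\frac12+(ca-C)\,\frac{h^{3/2}}{\rho(x,t_{k+1})^3}.$$
We fix $a$ so that $ca>C$.

\smallskip
{\sc Case 2:} $r(x,t_{k+1})\le3R\ell$ and $\xi_{k+1}(x)\ge0$. For large $R$ we have $r\le4R\ell$ on $Q:=B(x,3\ell)\times[t_k,t_{k+1}]$. Set $\beta:=b(t_k)+\Theta(2R\ell)$, which tends to $0$ with $h$. By Lemma \ref{Lu}(ii), a single formula $u=\varsigma(U-t)$ holds on a neighborhood of $(x,t_{k+1})$ of fixed size. Consequently,
\begin{equation}\label{shift}
u(y,t)\ge\beta\iff y\in E_{t+\varsigma\beta}\qquad\forall(y,t)\in Q .
\end{equation}
Since $b$ is increasing, $\xi_{k+1}(x)\ge0$ implies $\dist(x,E_{t_{k+1}+\varsigma\beta})\le\delta_{k+1}$. By Lemma \ref{Ldist} and $\delta_k-\delta_{k+1}=h^2$,
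$$\PP\big(\dist(X,E_{t_k+\varsigma\beta})\le\delta_k\big)\ge\PP\big(|\delta_{k+1}+\sqrt{2h}\,Z_1|\le\delta_k\big)\ge\frac12+ch^{3/2}-h^4 .$$
If this event occurs and $|X-x|\le\ell$, then \eqref{shift} gives $\xi_k(X)\ge0$, and $X\in K_k$ by \eqref{overlap}. Hence $\PP(X\in K_k)\ge\frac12+ch^{3/2}-2h^4>\frac12$.

\smallskip
{\sc Step 4} (conclusion). By \eqref{sandwich} we have $K_0\subset E_0$, so $K_k\subset E^h_k$. Steps 1--3 apply equally to $-u$, with $\{g\le0\}$ in place of $\{g\ge0\}$, because $F$ is odd and $\cL$ and $W$ are unchanged. This produces a barrier which starts in the complement of $E_0$. Altogether,
\begin{equation}\label{final}
\{u(\cdot,t_k)\ge C_*\ell^2\}\subset E^h_k\subset\{u(\cdot,t_k)>-C_*\ell^2\}\qquad\text{for }t_k\le T.
\end{equation}
In particular, $E^h_k$ is empty when $T-1\le t_k\le T$, and so at all later times, as is $E_{t_k}$. By \eqref{final}, every $x\in E^h_k\triangle E_{t_k}$ satisfies $|u(x,t_k)|\le25\,C_*h\log(1/h)$. Lemma \ref{Lu}(i) now gives \eqref{estB}. \qed

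\begin{Remark}
Outside any fixed neighborhood of $\cS$, the gradient $Du$ is bounded away from zero near $\M$. There \eqref{final} bounds the \emph{spatial} distance from the exact front by $O(h\log(1/h))$, at times after singularities as well as before them.
\end{Remark}

\section{On hypothesis (H1)}\label{SH1}
This section only collects consequences of known theorems.

\begin{Proposition}\label{PH1}
Hypothesis {\rm(H1)} holds in each of the following cases.
\begin{itemize}
\item[(i)] The boundary $\partial E_0$ has positive mean curvature.
\item[(ii)] Every singularity has, as a tangent flow of multiplicity one, a round sphere or (for $n\ge3$) a round cylinder $S^{n-2}\times\R$.
\end{itemize}
\end{Proposition}
\begin{proof}
In both cases the following facts are known.
\begin{enumerate}
\item The flow does not fatten. Near each singular point it moves strictly in one direction, so that $\M$ is the graph of a continuous arrival time $U$.
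\item At regular points approaching $\cS$ one has $|H|\to\infty$, and property (H1)(b) holds.
\item The set $\cS$ has Hausdorff dimension at most $n-2$.
\end{enumerate}
In case (i) these are results of \cite{ES,W00,W03,HK}. In case (ii), (1) and (2) are the mean convex neighborhood and canonical neighborhood theorems of \cite{CHH,CHHW}, together with the nonfattening theorem of \cite{HW}. The limits in (H1)(b) are then spheres, cylinders, bowl solitons or ancient ovals. Fact (3) follows from the stratification theorem of \cite{W97}.

It remains to check that $U$ is $C^1$ with the right critical points. Off a closed set of zero $(n-1)$-dimensional measure, $U$ is smooth with $|DU|=1/|H|>0$. By (2), $DU$ extends continuously by zero to that set. Almost every line in a given direction misses the set, so the extension is the weak gradient of $U$. This proves (H1)(a).
\end{proof}

In the plane, case (ii) always occurs \cite{GH,Gr}. In $\R^3$ all tangent flows have multiplicity one, by Bamler and Kleiner \cite{BK}. Combined with \cite{Br}, this puts every embedded sphere in case (ii). Combined with \cite{CCMS,CCS}, it does the same for a generic closed embedded surface.

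\begin{Corollary}
The estimate \eqref{estB} holds, for all times, when $\partial E_0$ is
\begin{itemize}
\item[(i)] a closed hypersurface of positive mean curvature in $\R^n$;
\item[(ii)] the boundary of any smooth bounded open set in $\R^2$;
\item[(iii)] any embedded sphere, or a generic closed embedded surface, in $\R^3$.
\end{itemize}
\end{Corollary}

\section{An example: the shrinking ball}\label{Sex}
We show that the logarithm in \eqref{estB} is necessary in every dimension. Let $E_0=B(0,1)$, which disappears at time $T_*=1/(2(n-1))$. As long as $E^h_k$ is nonempty, it is a ball $B(0,R_k)$. Write $R_{k+1}^2=2hs^2$ and $R_k^2=2h(s^2+\kappa)$, and let $Y:=Z_2^2+\dots+Z_n^2$. Then $\kappa$ is determined by
$$\PP\big((s+Z_1)^2+Y\le s^2+\kappa\big)=\tfrac12 .$$
Condition on $Y$, and expand $\sqrt{s^2+\kappa-Y}-s$ and the Gaussian distribution function. For bounded $\kappa$ and $s\to\infty$, the left-hand side equals
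$$\frac12+\frac1{\sqrt{2\pi}}\,\EE\Big[\frac{\kappa-Y}{2s}-\frac{(\kappa-Y)^2}{8s^3}-\frac{(\kappa-Y)^3}{48s^3}\Big]+O(s^{-5}).$$
The variable $Y$ has mean $n-1$, variance $2(n-1)$ and third central moment $8(n-1)$. Since the probability increases with $\kappa$, we find
$$\kappa=(n-1)\Big(1+\frac1{6s^2}\Big)+O(s^{-4}).$$
In terms of $y_k:=R_k^2/(2(n-1)h)$, this reads
$$y_k-y_{k+1}=1+\frac1{6(n-1)\,y_{k+1}}+O(y_{k+1}^{-2}).$$
Hence $y_k-\frac{\log y_k}{6(n-1)}$ decreases by $1+O(y_k^{-2})$ at each step, until $y_k$ falls below a fixed constant. These errors have a bounded sum.

From then on, the ball disappears in a bounded number of steps. To see this, rescale to $h=1$. The iterates of a fixed ball decrease. If none were empty, their limit would be a ball $B$ with $e^\Delta1_B\ge1/2$ on $\partial B$, which is impossible.

Since $y_0=T_*/h$, the first time $T_*^h$ at which the discrete ball is empty satisfies
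$$T_*^h=T_*-\frac{h\log(1/h)}{6(n-1)}+O(h).$$
At that time the origin belongs to the exact set but not to the discrete one. For small $h$, the distance from $(0,T_*^h)$ to the paraboloid $\M$ is $T_*-T^h_*$. So the order in \eqref{estB} is attained.

\section{Conclusions}
We have found two sharp rates for thresholding past singularities. For Lipschitz level set data the worst error has order $\sqrt{h\log(1/h)}$, and it is caused by the slow erosion of thin slabs. For smooth initial surfaces whose singularities are of mean convex type, the error has order $h\log(1/h)$. Thus such singularities cost only a logarithm with respect to the smooth case, and this logarithm is the value of a restraint function at the smallest resolved scale.

We have not proved a nearly first order bound for smooth initial data outside (H1), for instance in the presence of conical singularities. For these flows we have only Theorem \ref{TA}. The arguments also rely on the comparison principle, so they do not cover the multiphase scheme.

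\appendix
\section{Proof of Lemma \ref{Lcons}}
Put $\eps:=\sqrt h/\lambda$. We may assume that $\eps$ is small, since otherwise the statement is trivial. Choose coordinates in which $D\varphi(x,t)=p\,e_n$, and write $z=(z',z_n)$. We restrict attention to the region $|z'|,|z_n|\le\eps^{-1/10}$. There $\sqrt{2h}\,|z|\le\lambda$, and the complement contributes $O(\eps^3)$ to all the Gaussian integrals below.

Taylor's formula gives
$$f(z):=\frac{\varphi(x+\sqrt{2h}\,z,t-h)-\varphi(x,t)}{p\sqrt{2h}}
=z_n+\eps q_2(z)+\eps^2q_3(z)+O\big(\eps^3(1+|z|^4)\big).$$
Here $q_2$ and $q_3$ have bounded coefficients, $q_3$ is an odd polynomial of degree at most three, and $q_2$ is the even polynomial defined by
$$\eps q_2(z)=\frac{\sqrt h}{\sqrt2\,p}\big(D^2\varphi(x,t)\,z\cdot z-\varphi_t(x,t)\big).$$
In the same region $\partial_nf=1+O(\eps^{9/10})$. Hence $f(z)>0$ exactly when $z_n>\zeta(z')$, for a function $\zeta=O(\eps(1+|z'|^2))$. Substituting in $f(z',\zeta)=0$, we get
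$$\zeta(z')=-\eps q_2(z',0)+\eps^2\big(q_2\,\partial_nq_2-q_3\big)(z',0)+O\big(\eps^3(1+|z'|^6)\big).$$
The coefficient of $\eps^2$ is odd in $z'$, so its Gaussian mean vanishes. Since $\PP(Z_n>\zeta)=\frac12-\zeta/\sqrt{2\pi}+O(|\zeta|^3)$, the required probability is
$$\frac12+\frac{\eps\,\EE\,q_2(Z',0)}{\sqrt{2\pi}}+O(\eps^3)
=\frac12+\frac{\sqrt h}{2\sqrt\pi\,p}\big(F[\varphi]-\varphi_t\big)(x,t)+O(\eps^3).$$
This proves the lemma. \qed

\end{document}
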